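\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{On unique continuation and strong comparison \\
for pairs of planar $\cA$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We consider planar equations of $p$-Laplace type with measurable coefficients. We prove that the strong comparison principle, and unique continuation for two solutions, hold for all such equations if and only if $4/3\le p\le 4$. In this range two solutions either differ by a constant or have different gradients almost everywhere, and homogeneous equations obey a Wronsky-type theorem. For every other $p$ we construct two distinct ordered solutions that agree on an open set.
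\end{abstract}

{\let\thefootnote\relax\footnotetext{2020 Mathematics Subject Classification: Primary 35J92; Secondary 35B60, 35B51, 30C62.}}

\section{Introduction}

The difference of two solutions to an {\em equation of $p$-Laplace type}
\begin{equation}\label{eq}
\dv\cA(z,\nabla u)=0,\qquad 1<p<\infty,
\end{equation}
satisfies a linear equation whose ellipticity is governed by the gradients of the solutions themselves. This is what makes two basic questions difficult. Can two different solutions agree on an open set? Can they touch, if one lies below the other? A negative answer is known as {\em unique continuation} in the first case and as the {\em strong comparison principle} in the second.

We settle both questions in a domain $\Omega\subset\C$ for operators that are only measurable in $z$. We make the standard assumptions: $\cA(z,0)=0$ and
\begin{equation}\label{str}
\begin{split}
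\langle\cA(z,\xi)-\cA(z,\xi'),\xi-\xi'\rangle&\ge K^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|\cA(z,\xi)-\cA(z,\xi')|&\le K(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.
\end{split}
\end{equation}
Solutions are weak solutions in $W^{1,p}_{\rm loc}(\Omega)$; they are continuous by \cite{Se}. The model is
\begin{equation}\label{model}
\dv\bigl(\langle\sigma\nabla u,\nabla u\rangle^{(p-2)/2}\sigma\nabla u\bigr)=0,
\end{equation}
where the matrix $\sigma(z)$ is measurable, symmetric, bounded and uniformly positive definite.

\begin{thm}\label{main}
Let $4/3\le p\le4$ and let $u_1,u_2$ solve \eqref{eq} in $\Omega$. If $u_1-u_2$ is not constant, then
\begin{enumerate}
\item[\rm(i)] $\nabla u_1\ne\nabla u_2$ almost everywhere in $\Omega$;
\item[\rm(ii)] $u_1-u_2$ has no local maximum or minimum;
\item[\rm(iii)] for each $z_0\in\Omega$ there are $c,\gamma>0$ such that $\osc_{\bD(z_0,r)}(u_1-u_2)\ge cr^\gamma$ for all small $r$.
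\end{enumerate}
In particular, two solutions are identical if they agree on a set of positive measure, if they agree to infinite order at a point, or if they are ordered and touch.
\end{thm}

For $p=2$ this is classical, because $u_1-u_2$ is then locally the real part of a quasiregular mapping, see Chapter 16 in \cite{AIM}. For the $p$-Laplace equation itself the complex gradient is quasiregular, by work of B.~Bojarski and T.~Iwaniec \cite{BI2} and J.~Manfredi \cite{Man}. Critical points are therefore isolated, and Manfredi deduced the strong comparison principle. G.~Alessandrini and M.~Sigalotti \cite{AS} extended the study of critical points to \eqref{model} with Lipschitz $\sigma$. Unique continuation for a single solution, with Lipschitz coefficients and lower order terms, is treated by C.-Y.~Guo and M.~Kar \cite{GK} and recently by C.~Mercuri \cite{Me1}, \cite{Me2}. These methods differentiate the equation. For measurable coefficients we are not aware of a previous answer to either question, for any $p\neq 2$. On higher dimensions, where we make no claim about the $p$-Laplacian, see \cite{Al}, \cite{GM1} and \cite{Mar}.

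Our plan comes from J.~J\"a\"askel\"ainen's work \cite{J} on the reduced Beltrami equation. There a null Lagrangian is shown, by duality, to satisfy a weak reverse H\"older inequality. Almost all of its zeros are then of infinite order, and quasiregularity excludes such zeros. We apply this scheme to the Jacobian of $(u_1-u_2,v_1-v_2)$, where $v_i$ is the conjugate function of $u_i$. That mapping is not quasiregular, and two further ingredients are needed. One is a cut-off function, built from the solutions, that has finite energy for the dual equation; it is responsible for the exponents $4/3$ and $4$. The other is a counting argument in the plane, which bounds the order of vanishing.

\medskip

Suppose next that $\cA$ is {\em homogeneous}, that is, $\cA(z,t\xi)=|t|^{p-2}t\,\cA(z,\xi)$ for $t\in\R$, as in \eqref{model}. Then (i) can be strengthened. For linear equations the following is the Wronsky-type theorem of \cite{J}.

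\begin{thm}\label{wronsky}
Let $4/3\le p\le 4$, let $\cA$ be homogeneous, and let $u_1,u_2$ solve \eqref{eq} in $\Omega$. Unless a nontrivial linear combination of $u_1$ and $u_2$ is constant,
\[
\det(\nabla u_1,\nabla u_2)\ne0\qquad\text{almost everywhere in }\Omega.
\]
\end{thm}

Outside the stated range every one of these conclusions fails, already for the model equation.

\begin{thm}\label{counter}
Let $1<p<4/3$ or $4<p<\infty$. There are a domain $\Omega\subset\C$, an equation of the form \eqref{model}, and solutions $u_1\le u_2$ in $\Omega$ that agree on a nonempty open set but are not identical.
\end{thm}

Adding dummy variables gives such examples in every dimension $n\ge2$. Both solutions have to be nonconstant, by Theorem \ref{doubling} and Lemma \ref{pairs}, which hold for all $p$.

We write $\bD(z,r)$ for open disks, $\bD$ for the unit disk, and $tB$ for the disk $B$ dilated by $t$ about its center. Also, $J(f,g)=f_xg_y-f_yg_x$.

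\section{Growth property and order of vanishing}

A continuous function $u:\Omega\to\R$ has the {\em growth property} with constant $\Lambda\ge2$ if the following holds for $h=u$ and for $h=-u$. Whenever $h(z)>h(w)$ and $B:=\bD(z,\Lambda|z-w|)\subset\Omega$, the component of $B\cap\{h>h(w)\}$ containing $z$ contains a point $z'$ with
\[
h(z')-h(w)\ge8\bigl(h(z)-h(w)\bigr).
\]

\begin{thm}\label{doubling}
Let $u$ have the growth property in $40\bD$, and let $0<\osc_{40\bD}u\le L\osc_{\bD}u$. Then
\[
0<\osc_{\bD(z,2r)}u\le C(\Lambda,L)\osc_{\bD(z,r)}u,\qquad z\in\bD,\quad 0<r\le1.
\]
Consequently, a function with the growth property in a domain is constant if it is constant on a nonempty open subset.
\end{thm}

Growth in thin domains is a tool of E.~M.~Landis \cite{La}. Nodal domains were used in the present context by S.~Granlund and N.~Marola \cite{GM2}. Our use of planarity is in the spirit of the work of A.~Bou-Rabee, W.~Cooperman and S.~Ganguly on graphs \cite{BCG}.

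We first record some simple consequences of the definition. Clearly $\osc_Bu\le\frac14\osc_{\Lambda B}u$ if $\Lambda B\subset\Omega$, so bounded families with a common $\Lambda$ are locally equicontinuous. If $h=\pm u-c\ge0$ in $\bD(z,d)\subset\Omega$, then
\begin{equation}\label{harnack}
\tfrac78h(z)\le h(w)\le\tfrac87h(z),\qquad |w-z|\le d/(2\Lambda).
\end{equation}
To see this, apply the definition to $-h$ at whichever of $z,w$ has the smaller value of $h$. Hence $u$ is constant near any local extremum. In particular $u$ is {\em monotone}: no component of a set $\{\pm u>c\}$ is relatively compact in $\Omega$.

In the next two lemmas $u$ has the growth property in a domain $G$, and the constants depend only on $\Lambda$.

\begin{lem}\label{fat}
Let $h=\pm u-c_0$, $h(z)>0$ and $\bD(z,r)\subset G$. Let $D$ be the component of $\bD(z,r)\cap\{h>0\}$ containing $z$. Suppose $h\le M$ in $D$, and put $k=1+\log(M/h(z))$. Then $|D|\ge cr^2/k$, and $D$ contains a disk of radius $cr/k$.
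\end{lem}

\begin{proof}
Put $z_0=z$. Given $z_j\in D$, let $d_j=\dist(z_j,\partial D)$. If $\bD(z_j,\Lambda d_j)\subset\bD(z,r)$, then $h$ vanishes at the point of $\partial D$ nearest to $z_j$. So there is $z_{j+1}\in D\cap\bD(z_j,\Lambda d_j)$ with $h(z_{j+1})\ge8h(z_j)$. The process stops after producing at most $k$ points, and then $\Lambda\sum d_j\ge r$. The disks $\bD(z_j,d_j/(2\Lambda))$ are disjoint by \eqref{harnack}. Both claims follow, the first by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{count}
Let $\bD(z,2r)\subset G$. Let $n_k$ be the number of components of $G\cap\{|u|>2^{-k}\}$ that contain a point of $\bD(z,2r)$ where $|u|\ge2^{1-k}$. Then
\[
\sum_k\frac1{1+n_k}\le C,
\]
the sum being over the integers $k$ with $2\sup_{\bD(z,r)}|u|<2^{-k}<\sup_{\bD(z,1.1r)}|u|$.
\end{lem}

\begin{proof}
We may take $z=0$ and $r=1$. Let $k_1$ be the least index in the sum. There is $z_1$ with $1\le|z_1|<1.1$ and $|u(z_1)|>2^{-k_1}$. Rotate so that $\arg z_1=\pi/4$. By monotonicity, a path in $\{|u|>2^{-k_1}\}\cap[0.6,0.9]^2$ joins $z_1$ to $\partial\bD(z_1,0.1)$. After a reflection in the diagonal if necessary, its projection $I$ on the real axis has length at least $1/15$.

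For $x\in I$ let $y_k(x)$ be the least $y\ge0$ with $|u(x+iy)|\ge2^{-k}$, and put $\ell_k=y_k-y_{k+1}$. These functions are measurable and $\sum_k\ell_k\le1$. So it suffices to prove
\begin{equation}\label{ell}
\int_I\ell_k\,dx\ge\frac{c}{1+n_k}.
\end{equation}

Fix $k$ with $n_k<\infty$. Put $T=2^{-k}$, $\delta=|I|/(16\Lambda^2(1+n_k))$ and $I'=\{x\in I:\ell_k(x)\le\delta\}$. For $x\in I'$ let $w=x+iy_{k+1}(x)$. Then $|u|\le T/2$ on the segment $[x,w]$. Since $w\notin\bD$, the disk $\bD(w,\Lambda^2\delta)$ lies in the upper half of $2\bD$. Within distance $\delta$ of $w$ there is a point where $|u|=T$, say $u=T$. The growth property for $-u$ gives
\begin{center}
a path in $\{u<T\}$ from $w$ to a point where $u\le-3T$,
\end{center}
contained in $\bD(w,\Lambda\delta)$. This path passes through a point where $u=-T$. So the growth property for $u$ gives
\begin{center}
a path in $\{u>-T\}$ from $w$ to a point where $u\ge3T$,
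\end{center}
contained in $\bD(w,\Lambda^2\delta)$. The case $u=-T$ is symmetric. We take all paths polygonal.

Do this for each of the $m$ points of a maximal $2\Lambda^2\delta$-separated subset of $I'$, assuming $I'\ne\emptyset$. The endpoints of the $2m$ paths lie in $n\le n_k$ components of $\{|u|>T\}$. In each of these components join the endpoints by a compact connected polygonal set. Call these sets $\Gamma_1,\dots,\Gamma_n$, and stop each path when it first meets one of them. A path of the first kind stops on a set where $u<-T$, and one of the second kind on a set where $u>T$.

Let $Y_x$ be the union of $[x,w]$ and the two stopped paths, with $x$ and the two terminal points removed. The sets $Y_x$ lie in disjoint vertical strips, and the connected sets $Y_x$, $\Gamma_l$ and $I$ are pairwise disjoint. Each $Y_x$ is attached to $I$ and to two different sets $\Gamma_l$. The union of all these sets is a finite plane graph. Contracting edges, we obtain a simple planar bipartite graph with $m+n+1$ vertices and $3m$ edges. Euler's formula gives $3m\le2(m+n+1)-4$, so $m\le2n_k$. Therefore $|I'|\le4\Lambda^2\delta m\le|I|/2$, and \eqref{ell} follows.
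\end{proof}

\begin{proof}[Proof of Theorem \ref{doubling}]
Let $G=40\bD$ and normalize $\osc_Gu=1$. For $z\in3\bD$ put $\mu(z,r)=\sup_{\bD(z,r)}|u-u(z)|$. We apply Lemma \ref{count} to $u-u(z)$ twice, with two different bounds for $n_k$.

\medskip
\noindent{\em Step 1. \; A first lower bound}
\smallskip

\noindent We claim that
\begin{equation}\label{nk}
n_k\le C(1+k/j)\qquad\text{if }k\ge0,\ j\ge1\text{ and }\bD(z,3^{j+1}r)\subset G.
\end{equation}
Let $D$ be one of the components counted by $n_k$, and let $h=|u-u(z)|-2^{-k}$ on $D$. Put $M_i=\sup_{D\cap\bD(z,3^ir)}h$ and $k_i(D)=1+\log(M_{i+1}/M_i)$. Since $M_1\ge2^{-k}$ and $M_{j+1}\le1$, we have $\sum_{i=1}^jk_i(D)\le j+k$. Hence
\[
\sum_{i=1}^j\frac1{k_i(D)}\ge\frac{j^2}{j+k}.
\]
Apply Lemma \ref{fat} with radius $3^ir$ at a point of $D\cap\bD(z,3^ir)$ where $h\ge M_i/2$. It gives $|D\cap\bD(z,3^{i+1}r)|\ge c\,9^ir^2/k_i(D)$. The components are disjoint, so $\sum_D1/k_i(D)\le C$ for each $i$. Summing over $i$ proves \eqref{nk}.

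Now let $r_i=4(1.1)^{-i}$ and $L_i=\log_2(1/\mu(z,r_i))$. As $\bD\subset\bD(z,4)$, we have $L_0\le\log_2(2L)$. For $r=r_i$, $i\ge1$, we can use \eqref{nk} with $j\ge ci$. Lemma \ref{count} becomes
\[
\sum_{L_{i-1}<k<L_i-1}\frac1{i+k}\le\frac Ci .
\]
Thus $L_i$ is finite and $i+1+L_i\le(1+C/i)(i+L_{i-1})$. It follows that $L_i\le C(i+1)^C$, that is,
\begin{equation}\label{quasi}
\mu(z,r)\ge\exp\bigl(-C\log^C(16/r)\bigr),\qquad z\in3\bD,\quad 0<r\le4.
\end{equation}

\medskip
\noindent{\em Step 2. \; All components are large}
\smallskip

\noindent Let $z\in\bD$ and $h=\pm(u-u(z))-2^{-k}$, so that $h\le1$. Let $D$ be a component of $\{h>0\}$ that meets $2\bD$. We show that $D$ contains a disk of radius $d_*=d_*(\Lambda,L)$.

Suppose $\bD(w,d)\subset D$ with $w\in3\bD$ and $d<d_*$. This disk contains a point where $h\ge\mu(w,d)/2$. Apply Lemma \ref{fat} there with radius $d^{1/4}$, and use \eqref{quasi}. If $d_*$ is small, we find in $D$ a disk of radius $d^{1/2}$ whose center is within $2d^{1/4}$ of $w$. Start from any small disk in $D\cap2\bD$ and repeat this until the radius is at least $d_*$. The center moves in total by at most $2\sum_{i\ge0}d_*^{2^i/4}<1$, so it stays in $3\bD$. This proves the claim.

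Hence $n_k\le1600/d_*^2$ for all $k$ and all $r\le1/2$. Lemma \ref{count} now gives $\mu(z,1.1r)\le C\mu(z,r)$ for such $r$. Together with \eqref{quasi} this proves the inequality of the theorem. It shows also that the open set where a function with the growth property is locally constant is relatively closed, which is the last assertion.
\end{proof}

\section{Conjugate equation}

Let $q=p/(p-1)$. In a disk, a solution $u$ of \eqref{eq} has a conjugate $v\in W^{1,q}_{\rm loc}$ with $\nabla v=i\cA(z,\nabla u)$. By \eqref{str}, $\cA(z,\cdot)$ is a homeomorphism of $\C$, and $\cA^*(z,\xi)=i\cA^{-1}(z,-i\xi)$ satisfies \eqref{str} with exponent $q$ and another $K$. The function $v$ solves $\dv\cA^*(z,\nabla v)=0$, with conjugate $-u$. In particular it is continuous. Moreover,
\begin{equation}\label{pair}
|\nabla u|^p+|\nabla v|^q\le K'J(u,v),\qquad K'=K'(p,K).
\end{equation}
We call any continuous $u\in W^{1,p}_{\rm loc}$, $v\in W^{1,q}_{\rm loc}$ satisfying \eqref{pair} a {\em $p$-pair}. Then $|\nabla v|$ is comparable to $|\nabla u|^{p-1}$, and $(v,-u)$ is a $q$-pair. All integral estimates below come from the identity
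\begin{equation}\label{null}
\int J(f,g)=0,\qquad f\in W^{1,p}_{\rm loc},\ g\in W^{1,q}_{\rm loc},\ \text{one of them compactly supported.}
\end{equation}

We need a form of Lebesgue's oscillation lemma.

\begin{lem}\label{ring}
Let $f\in W^{1,p}_{\rm loc}(G)$ be continuous and monotone in a disk $G$. Let $\eta\in W^{1,q}(G)$ be continuous and compactly supported, with $\eta=1$ on a disk $B$. Then
\[
\osc_Bf\le\int_G|\nabla f||\nabla\eta|.
\]
\end{lem}

\begin{proof}
Let $z,w\in B$ and $\eps>0$, and let $G'\Subset G$ be a disk containing the support of $\eta$. By monotonicity there are paths from $z$ and $w$ to $\partial G'$ on which $f>f(z)-\eps$ and $f<f(w)+\eps$, respectively. For large $j$ the mollifications $f_j$ satisfy the same inequalities, while $\eta_j=1$ on $[z,w]$ and $\eta_j=0$ outside $G'$. If $t\in(0,1)$ is a regular value of $\eta_j$, then one of the Jordan curves in $\{\eta_j=t\}$ surrounds $[z,w]$, and so meets both paths. The coarea formula gives $f(z)-f(w)-2\eps\le\int|\nabla f_j||\nabla\eta_j|$. Let $j\to\infty$ and $\eps\to0$.
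\end{proof}

Let $u$ be continuous and monotone in $\Omega$, and let $G\Subset\Omega$ be a disk. A {\em piece} of $u$ in $G$ is a function $s=h\chi_D$, where $h=\pm u-c$ and $D$ is a union of components of $G\cap\{h>0\}$. It is continuous. If $u$ is a Sobolev function, then so is $s$, with $\nabla s=\chi_D\nabla h$; indeed, $(h-\eps)_+\chi_D$ is locally equal to $(h-\eps)_+$ or to $0$.

A piece is monotone in $G$. For superlevel sets this is clear. If a component $E$ of $\{s<t\}$, $t>0$, were relatively compact, then $h=t$ on $\partial E$, and so $h\ge t$ on $\overline E$. Thus $\overline E\subset D$ and $s\ge t$ on $E$, which is absurd.

\begin{lem}\label{crit}
Let $u$ be continuous and monotone in $\Omega$, and let $0<\rho<1$. Suppose that
\begin{equation}\label{log}
\osc_{\rho G}\log(M-s)\le C_0
\end{equation}
for all disks $G\Subset\Omega$, all pieces $s$ in $G$ and all $M>\sup_Gs$. Then $u$ has the growth property with $\Lambda=\Lambda(\rho,C_0)$.
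\end{lem}

\begin{proof}
Choose $n$ with $(1-e^{-C_0})^n<1/8$ and put $\Lambda=3\rho^{-n}$. Given $h,z,w$ as in the definition, let $G_j=\bD(z,2\rho^{-j}|z-w|)$. Let $D$ be the component of $G_n\cap\{h>h(w)\}$ containing $z$, and $s=(h-h(w))\chi_D$. This is a piece in each $G_j$, $j\le n$, and $s(w)=0$. So \eqref{log} gives $\sup_{G_{j-1}}s\le(1-e^{-C_0})\sup_{G_j}s$. Hence $\sup_{G_n}s>8s(z)$.
\end{proof}

\begin{lem}\label{pairs}
Both members of a $p$-pair have the growth property, with $\Lambda=\Lambda(p,K')$. If $(u,v)$ is a $p$-pair in $16\bD$ with $u(0)=v(0)=0$ and $|u|\le1$, then
\begin{equation}\label{cacc}
\int_{8\bD}\bigl(|\nabla u|^p+|\nabla v|^q\bigr)+\sup_{4\bD}|v|\le C(p,K').
\end{equation}
A sequence of such pairs has a subsequence converging in $4\bD$, locally uniformly and weakly in $W^{1,p}\times W^{1,q}$, to a $p$-pair.
\end{lem}

\begin{proof}
If $D$ were a relatively compact component of $\{\pm u>c\}$, then \eqref{null} with $f=(\pm u-c)\chi_D$ and $g=v$ would give $\nabla f=0$. So $u$ is monotone. To verify \eqref{log} we use Moser's logarithmic estimate \cite{Mo}. Rescale so that $G=\bD$, and let $\phi\in C_0^\infty(\bD)$ be nonnegative with $\phi=1$ on $\frac12\bD$. Take $f=\phi^p((M-s)^{1-p}-M^{1-p})$ and $g=v$ in \eqref{null}. This gives
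\[
\int\phi^p\frac{|\nabla s|^p}{(M-s)^p}\le C\int\phi^{p-1}|\nabla\phi|\frac{|\nabla s|^{p-1}}{(M-s)^{p-1}} .
\]
Thus $\int_{\frac12\bD}|\nabla\log(M-s)|^p\le C$. Lemma \ref{ring} with a Lipschitz $\eta$ yields \eqref{log} for $\rho=1/4$. The same applies to the $q$-pair $(v,-u)$.

The integral bound in \eqref{cacc} follows from $f=\phi^pu$ with a suitable cut-off $\phi$, and the bound for $v$ then follows from Lemma \ref{ring}. Equicontinuity gives a convergent subsequence. Since $\int\phi J(u_j,v_j)=-\int u_jJ(\phi,v_j)$ converges for every test function $\phi$, inequality \eqref{pair} passes to the limit by lower semicontinuity.
\end{proof}

We now construct the cut-off function. The proof uses extension by zero, as in Rad\'o's theorem on holomorphic functions.

\begin{lem}\label{cutoff}
Let $p\ge2$, and let $(u,v)$ be a $p$-pair in $16\bD$ with $u(0)=v(0)=0$, $|u|\le1$ and $\osc_\bD u\ge\beta>0$. There are $\eps,\rho,C>0$, depending only on $p,K',\beta$, with the following properties. The component $N$ of $\{|u|+|v|<\eps\}$ containing $0$ lies in $\frac12\bD$. There is a continuous $\eta\in W^{1,q}$ with compact support in $\bD$ such that
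\[
0\le\eta\le1,\qquad\eta=1\text{ on }\rho\bD,\qquad|\nabla\eta|\le C\bigl(|\nabla u|+|\nabla u|^{p-1}\bigr).
\]
\end{lem}

\begin{proof}
Suppose no $\eps$ works. By Lemma \ref{pairs} and Hausdorff convergence of continua, we obtain a $p$-pair in $4\bD$ with $u$ nonconstant that vanishes on a continuum $E\subset\frac12\overline\bD$ joining $0$ to $\partial(\frac12\bD)$. Rotate so that $\frac12\in E$, and let $R=(0,\frac12)\times(-1,1)$. Let $R_+$ be the component of $R\setminus E$ containing $R\cap\{y>\frac12\}$. It does not meet $\{y<-\frac12\}$, since otherwise a curve disjoint from $E$ would separate $0$ from $\frac12$.

As $u=v=0$ on $R\cap\partial R_+$, the functions $u\chi_{R_+}$ and $v\chi_{R_+}$ form a $p$-pair in $R$. The first of them vanishes on an open set, hence in all of $R$, by Lemma \ref{pairs} and Theorem \ref{doubling}. So $u=0$ in $R_+$, and for the same reason $u\equiv0$. This is a contradiction.

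Finally put $\eta=\chi_N\min\{1,(2-4(|u|+|v|)/\eps)_+\}$. By equicontinuity, $\eta=1$ on a disk $\rho\bD$ of controlled radius.
\end{proof}

\section{Weak reverse H\"older inequality}

In this section $2\le p\le4$. Let $u_1,u_2$ solve \eqref{eq}. By Lemma \ref{pairs} and Theorem \ref{doubling}, every point of $\Omega$ is the center of a disk $B_0$ with $16B_0\Subset\Omega$ such that, for some $\beta>0$,
\begin{equation}\label{beta}
\osc_Bu_i\ge\beta\osc_{16B}u_i\qquad\text{for all disks }B\subset B_0,\quad i=1,2.
\end{equation}
Let $v_1,v_2$ be the conjugates in $16B_0$, and put
\[
U=u_1-u_2,\qquad V=v_1-v_2,\qquad a=|\nabla u_1|+|\nabla u_2|,\qquad\omega=J(U,V)^{1/2}.
\]
By \eqref{str},
\begin{equation}\label{omega}
\omega\approx a^{(p-2)/2}|\nabla U|\approx a^{(2-p)/2}|\nabla V|
\end{equation}
where $a>0$, while $\omega$, $\nabla U$ and $\nabla V$ vanish where $a=0$. As in the proof of Lemma \ref{pairs}, it follows from \eqref{null} that $U$ and $V$ are monotone.

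\begin{thm}\label{reverse}
For every disk $B$ of radius $r$ with $2B\Subset B_0$,
\begin{equation}\label{wrh}
\biggl(\frac1{r^2}\int_{\rho B}\omega^2\biggr)^{1/2}\le C\biggl(\frac1{r^2}\int_{2B}\omega^{4/3}\biggr)^{3/4}.
\end{equation}
Moreover, $U$ and $V$ have the growth property in $B_0$. The constants $\rho\in(0,1)$, $C$ and $\Lambda$ depend only on $p$, $K$ and $\beta$.
\end{thm}

\begin{proof}
We may assume that $u_1$ and $u_2$ are not both constant in $16B$. If $B=\bD(z_0,r)$ and $\alpha>0$, the functions $(u_i(z_0+rz)-u_i(z_0))/(\alpha r)$ solve the equation with operator $\alpha^{1-p}\cA(z_0+rz,\alpha\xi)$, which again satisfies \eqref{str}. So we may take $B=\bD$, $u_i(0)=v_i(0)=0$ and $\max_i\osc_{16\bD}u_i=1$. By \eqref{cacc}, the function $m=1+a^{p/2}$ then has bounded norm in $L^2(2\bD)$.

Let $\eta$ be given by Lemma \ref{cutoff} for the pair $(u_i,v_i)$ at which the maximum is attained. Then $|\nabla\eta|\le C(a+a^{p-1})$, and \eqref{omega} gives
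\begin{equation}\label{key}
|\nabla U||\nabla\eta|\le C\omega\bigl(a^{(4-p)/2}+a^{p/2}\bigr)\le C\omega m,
\qquad|\nabla V|\le C\omega a^{(p-2)/2}\le C\omega m.
\end{equation}
The assumption $p\le4$ ensures that no negative power of $a$ appears here.

Take $f=U$ and $g=\eta^2V$ in \eqref{null}. By \eqref{key},
\[
\int\eta^2\omega^2\le2\osc_\bD V\int\eta|\nabla U||\nabla\eta|\le C\osc_\bD V\,\|\eta\omega\|_{L^2}.
\]
Lemma \ref{ring}, with a Lipschitz cut-off, and H\"older's inequality now give
\[
\|\omega\|_{L^2(\rho\bD)}\le C\osc_\bD V\le C\int_{2\bD}|\nabla V|
\le C\|\omega\|_{L^{4/3}(2\bD)}\biggl(\int_{2\bD}a^{2p-4}\biggr)^{1/4}.
\]
Since $0\le2p-4\le p$, this proves \eqref{wrh}.

Next let $s=h\chi_D$ be a piece of $U$ or of $V$ in $G=2\bD$, and let $M>\sup s$. Put
\[
S=\frac1{M-s}-\frac1M,\qquad\widetilde\omega=\frac{\omega\chi_D}{M-s}.
\]
Note that $0\le S\le\chi_D/(M-s)$.

If $s$ is a piece of $U$, take $f=\phi^2S$ and $g=V$ in \eqref{null}, where $\phi\in C_0^\infty(2\bD)$ is nonnegative and equals $1$ on $\bD$. By \eqref{key}, $\int\phi^2\widetilde\omega^2\le C\int\phi\,\widetilde\omega m$, so $\|\widetilde\omega\|_{L^2(\bD)}\le C$. Lemma \ref{ring} with the function $\eta$ gives
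\[
\osc_{\rho\bD}\log(M-s)\le\int_D\frac{|\nabla U||\nabla\eta|}{M-s}\le C\int_\bD\widetilde\omega m\le C.
\]

If $s$ is a piece of $V$, the two cut-offs exchange roles. With $f=U$ and $g=\eta^2S$ we get $\int\eta^2\widetilde\omega^2\le C\int\eta\,\widetilde\omega m$, so $\|\widetilde\omega\|_{L^2(\rho\bD)}\le C$. Lemma \ref{ring} with a Lipschitz cut-off gives
\[
\osc_{\frac\rho2\bD}\log(M-s)\le C\int_{D\cap\rho\bD}\frac{|\nabla V|}{M-s}\le C\int_{\rho\bD}\widetilde\omega m\le C.
\]
In both cases Lemma \ref{crit} applies.
\end{proof}

\section{Zeros of infinite order. Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
If $4/3\le p<2$, then $2<q\le4$, and passing locally to the conjugate equation turns $(U,V)$ into $(V,-U)$. Theorem \ref{reverse} covers both functions. So for all $p\in[4/3,4]$ the function $u_1-u_2$ has the growth property near every point.

Assume that it is not constant. By Theorem \ref{doubling} and connectedness it is not constant on any open set. Now (ii) follows from \eqref{harnack}, and (iii) follows by iterating the inequality of Theorem \ref{doubling}. The same conclusions hold locally for $v_1-v_2$.

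Claim (i) is local and invariant under conjugation, so let $2\le p\le4$. By \eqref{omega}, the set where $\nabla u_1=\nabla u_2$ is $E=\{\omega=0\}$. Suppose that $z_0$ is a density point of $E$. We use the iteration from Section 4 of \cite{J}, which goes back to \cite{BI1}. Put $\Phi(r)=\int_{\bD(z_0,r)}\omega^2$. By \eqref{wrh} and H\"older's inequality,
\[
\Phi(\rho r)\le C\biggl(\frac{|\bD(z_0,2r)\setminus E|}{r^2}\biggr)^{1/2}\Phi(2r).
\]
For any $n$, the factor in front of $\Phi(2r)$ is less than $(\rho/2)^n$ when $r$ is small. Hence $\Phi(r)=\cO(r^n)$ for every $n$. By Lemma \ref{ring} and \eqref{omega},
\[
\osc_{\bD(z_0,r)}V\le\frac Cr\int_{\bD(z_0,2r)}|\nabla V|\le\frac Cr\,\Phi(2r)^{1/2}\biggl(\int_{B_0}a^{p-2}\biggr)^{1/2}.
\]
So $V-V(z_0)$ vanishes to infinite order at $z_0$, which contradicts (iii) for $V$. Thus $|E|=0$.

For the last sentence of the theorem, recall that $\nabla u_1=\nabla u_2$ almost everywhere on $\{u_1=u_2\}$.
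\end{proof}

\section{The Wronskian. Proof of Theorem \ref{wronsky}}

The determinant $J(u_1,u_2)$ may change sign. We show that its absolute value nevertheless satisfies a reverse H\"older inequality. The following rigidity statement is needed.

\begin{lem}\label{rigid}
Let $p\ge2$ and let $(u,v)$ be a $p$-pair in $\bD$ with $u$ nonconstant. Let $W$ be continuous, with $\int WJ(u,\phi)=0$ for all $\phi\in C_0^\infty(\bD)$. Then $W-tu$ has a local extremum for some $t\in\R$.
\end{lem}

\begin{proof}
Let $F=(u,v)$. By Lemma \ref{cutoff}, rescaled, each $z\in\bD$ has arbitrarily small neighborhoods $N\Subset\bD$ that are components of $F^{-1}(Y)$, where $Y$ is an open rhombus centered at $F(z)$. So $F$ is light. Let $d$ be the degree of the proper map $F:N\to Y$. The formula
\begin{equation}\label{deg}
\int_Ng(F)J(u,v)=d\int_Yg,\qquad g\in C(Y)\text{ compactly supported},
\end{equation}
follows from the smooth case by mollification. Since $u$ is not constant on $N$, \eqref{pair} gives $d\ge1$. Hence $F(N)=Y$, and $F$ is open. By Sto\"ilow's theorem a continuous, light and open planar map is a local homeomorphism outside a discrete set, see \cite{LP}. So we may choose $N$ such that $F:N\to Y$ is a homeomorphism.

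By density, the hypothesis holds for $\phi=\chi_N\psi(F)\in W^{1,q}$, where $\psi\in C_0^\infty(Y)$. Here $J(u,\phi)=\chi_N\,\partial_2\psi(F)J(u,v)$, so \eqref{deg} gives $\int_Y(W\circ F^{-1})\,\partial_2\psi=0$. Therefore $W=h(u)$ in $N$, with $h$ continuous on an interval. Choose $t$ so that $h(s)-ts$ takes the same value at two points. It has a local extremum between them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wronsky}]
Every linear combination of $u_1,u_2$ is a difference of two solutions. By Theorem \ref{main}, no nontrivial combination is constant on an open set. By homogeneity, a relation $\alpha_1\nabla u_1=\alpha_2\nabla u_2$ at a point is equivalent to $|\alpha_1|^{p-2}\alpha_1\nabla v_1=|\alpha_2|^{p-2}\alpha_2\nabla v_2$. So we may work locally and assume $2\le p\le4$.

\medskip
\noindent{\em Step 1. \; Normalization}
\smallskip

\noindent Condition \eqref{beta} is unchanged if the $u_i$ are multiplied by constants. So all combinations $Z=\alpha_1u_1+\alpha_2u_2$ have the growth property in $B_0$ with one constant $\Lambda$. Let $B_1=\frac1{50}B_0$. The ratio $\osc_{40B_1}Z/\osc_{B_1}Z$ is continuous on the circle $\alpha_1^2+\alpha_2^2=1$, and hence bounded. By Theorem \ref{doubling},
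\begin{equation}\label{unif}
\osc_{2B}Z\le C\osc_BZ\qquad\text{for all }Z\text{ and all disks }B\subset B_1.
\end{equation}

Fix a disk $B$ with $16B\subset B_1$; the constants below do not depend on it. Rescale so that $B=\bD$, $u_i(0)=v_i(0)=0$ and $\osc_\bD u_i=1$ for both $i$. Write $u=u_1$, and choose $z_\pm\in\overline\bD$ with $u(z_+)-u(z_-)=1$. Put
\[
\tau=u_2(z_+)-u_2(z_-)\in[-1,1],\qquad W=\frac{u_2-\tau u}{\osc_\bD(u_2-\tau u)}.
\]
Then $W(z_+)=W(z_-)$ and $\osc_\bD W=1$. By \eqref{unif}, $|u|+|u_2|+|W|\le C$ in $16\bD$.

\medskip
\noindent{\em Step 2. \; Upper bound}
\smallskip

\noindent We claim that $\int_\bD|\nabla u|^{p-2}|\nabla W|^2\le C$. If $|\tau|\le1/2$, the denominator of $W$ is at least $1/2$, and the claim follows from \eqref{cacc}. If $|\tau|>1/2$, let $U,V,a,\omega$ refer to the solutions $u_2$ and $\tau u$. Then \eqref{null} with $f=\phi^2U$ and $g=V$ gives $\int_\bD\omega^2\le C(\osc_{2\bD}U)^2\int_{2\bD}a^{p-2}$. The claim follows from \eqref{omega}, because $a\ge|\nabla u|/2$.

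By Gehring's lemma, $\nabla u$ is bounded in $L^{p+\eps}(\bD)$ for some $\eps(p,K)>0$, see \cite{ME}. Since
\[
|J(u,W)|\le|\nabla u|^{(4-p)/2}\cdot|\nabla u|^{(p-2)/2}|\nabla W|,\qquad0\le4-p\le p,
\]
we obtain $\|J(u,W)\|_{L^s(\bD)}\le C$ for some $s=s(p,K)>1$.

\medskip
\noindent{\em Step 3. \; Lower bound}
\smallskip

\noindent We claim that $\|J(u,W)\|_{L^1(\bD)}\ge c$. Otherwise the norm tends to zero along a sequence of disks. By Lemma \ref{pairs} and equicontinuity, we may assume that the normalized functions $u,v_1,W$ converge locally uniformly in $4\bD$, that $\nabla u$ converges weakly, and that the points $z_\pm$ converge. As $\int WJ(u,\phi)=-\int\phi J(u,W)$ along the sequence, the limit satisfies the hypotheses of Lemma \ref{rigid}. So in the limit some $W-tu$ has a local extremum in $\bD$.

Both \eqref{harnack} and \eqref{unif} pass to uniform limits. By the first, $W-tu$ is constant on a small disk, and by the second it is constant on $\overline\bD$. Evaluating at $z_\pm$ gives $t=0$. This contradicts $\osc_\bD W=1$.

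\medskip

Steps 2 and 3 together are a reverse H\"older inequality for $|J(u_1,u_2)|$. By H\"older's inequality they imply $|B\cap\{J(u_1,u_2)\ne0\}|\ge c|B|$. So the zero set of $J(u_1,u_2)$ has no density point in $B_1$.
\end{proof}

\section{Counterexamples. Proof of Theorem \ref{counter}}

We first bend a line into a curve that resembles, down to a prescribed scale, a snowflake of dimension close to $2$. Maps of this kind go back to P.~Tukia \cite{Tu}; compare also the parametrization of Grushin planes in \cite{RV}, and \cite{Bj} on Poincar\'e inequalities for related weights. We need a version that is the identity outside a strip. Throughout, $\zeta=x+iy$.

\begin{lem}\label{snake}
There are numbers $\theta>0$ arbitrarily close to $1/2$ with the following property. For each $0<\delta\le1$ there is a sense-preserving piecewise affine homeomorphism $F_\delta$ of $\C$, equal to the identity for $|y|\ge1$, such that $|F_\delta(\zeta)-\zeta|\le3$. For $|y|<1$ both singular values of $DF_\delta$ are comparable to $\max(|y|,\delta)^{-\theta}$, with constants independent of $\delta$.
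\end{lem}

\begin{proof}
All maps below are sense-preserving and piecewise affine. We use the fact that such a homeomorphism between the boundaries of two simple polygons extends to one between the polygons.

Let $Q=[-\frac12,\frac12]^2$ and let $O$ be the octagon $Q\cap\{|x|+|y|\le\frac34\}$. Its four sides on $\partial Q$ are called {\em doors}. For $e\in\{\text{top},\text{right},\text{bottom}\}$ fix a homeomorphism $P_e:Q\to O$ that maps the left side of $Q$ affinely onto the left door, and the right side affinely onto the door $e$. A {\em copy} of a map is its composition with a homothety or translation in the source and a similarity in the target.

Let $M=16m+1$, and cut $Q$ into $M^2$ square cells indexed by $(i,j)$, $|i|,|j|\le8m$. Consider the chain of cells that runs straight from $(-8m,0)$ to $(0,0)$ and then straight to the door $e$. For $l=1,\dots,m$ replace its cell $(1-4l,0)$ by a detour that climbs the column $-4l$ to the row $4m$, crosses over, and descends the column $2-4l$. The new chain has $N=M+8m^2$ cells, and two of them share a side only if they are consecutive. Inscribe a scaled copy of $O$ in each cell. These small octagons form a simple polygon $\Pi_e\subset O$, which meets $\partial O$ only in two small doors, centered in the left door and in the door $e$.

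The strip $Q'=Q\cap\{|y|\le1/(2N)\}$ consists of $N$ squares. Map them in order onto the small octagons by copies of the maps $P_{e'}$, choosing $e'$ according to the turn of the chain. This gives a homeomorphism $Q'\to\Pi_e$. Each of $Q\setminus Q'$ and $O\setminus\Pi_e$ consists of two simple polygons. So the map extends to a homeomorphism $S_e:Q\to O$ that agrees with $P_e$ on the horizontal sides of $Q$ and is affine on the four remaining segments of the vertical sides. On both vertical sides $S_e(x,y)=P_e(x,\vartheta(y))$, with a function $\vartheta$ that does not depend on $e$.

Let $F^0$ be a homeomorphism of $\C$ that commutes with $\zeta\mapsto\zeta+1$, is the identity for $|y|\ge1$, preserves $[-\frac12,\frac12]\times[-1,1]$, and equals $P_{\rm right}$ on $Q$. Suppose that $F^n$ is a copy of some $P_e$ on each of the squares tiling $\{|y|\le N^{-n}/2\}$. Replace every such copy by the corresponding copy of $S_e$. Each square keeps its image, nothing changes on the horizontal sides, and adjacent maps agree on the vertical sides. We thus get a homeomorphism $F^{n+1}$ of the same form.

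For $N^{-j-1}<2|y|<N^{-j}$, $j<n$, the map $F^n$ consists of copies of the three maps $S_e$, with derivative multiplied by $(N/M)^j$. For $2|y|<N^{-n}$ it consists of copies of the $P_e$, with factor $(N/M)^n$. Write $N/M=N^\theta$, and note that $\theta\to1/2$ as $m\to\infty$. Take $F_\delta=F^n$, where $N^{-n-1}<\delta\le N^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Put $\kappa=\max(p,q)-2$. By assumption $\kappa>2$, so we can fix $\theta$ in Lemma \ref{snake} with $\theta\kappa>1$.

\medskip
\noindent{\em Step 1. \; The equation}
\smallskip

\noindent For $k\ge1$ let $I_k=[2^{-k},2^{1-k}]$, with center $c_k$ and half-length $h_k$. Put $\delta_k=2^{-3k/(\theta\kappa-1)}$. For $y\in I_k$ define
\[
F(\zeta)=ic_k+h_kF_{\delta_k}\Bigl(\frac{\zeta-ic_k}{h_k}\Bigr),\qquad
\lambda(y)=\biggl(\frac{h_k^{-2}(y-c_k)^2+\delta_k^2}{1+\delta_k^2}\biggr)^{-\theta/2}.
\]
For $y\notin(0,1]$ let $F(\zeta)=\zeta$ and $\lambda=1$. Then $F$ is a homeomorphism of $\C$, piecewise affine off the real axis, and both singular values of $DF$ are comparable to $\lambda\ge1$. In particular $F^{-1}$ is Lipschitz. On $(0,1]$ the function $\lambda$ is locally Lipschitz, and
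\begin{equation}\label{lam}
\lambda+|\lambda'|\le Cy^{-C},\qquad\int_{I_k}\lambda^{-\kappa}\ge c2^{-k},\qquad
\int_{I_k}\lambda^{\kappa}\ge c2^{-k}\delta_k^{1-\theta\kappa}=c4^k .
\end{equation}
Define $\sigma$ by
\[
\sigma\circ F=\bigl(\lambda^{2-p}/\det DF\bigr)^{2/p}\,DF\,DF^{T}.
\]
This matrix is symmetric, bounded and uniformly positive definite. Let $\cA$ be the operator in \eqref{model}. For Lipschitz $u$ and a test function $\phi$, a change of variables off the real axis gives
\begin{equation}\label{change}
\int\langle\cA(z,\nabla(u\circ F^{-1})),\nabla\phi\rangle=\int\langle X_u,\nabla(\phi\circ F)\rangle,\qquad
X_u:=\lambda^{2-p}|\nabla u|^{p-2}\nabla u,
\end{equation}
and both integrals converge absolutely.

Suppose that, in some open set, $X_u$ is locally Lipschitz for $y\ne0$, that $\dv X_u\le0$ there, and that the second component of $X_u$ is continuous across $y=0$. Integrate by parts in \eqref{change} over $|y|>\eps$ and let $\eps\to0$. The boundary terms cancel in the limit, so $u\circ F^{-1}$ is a supersolution of \eqref{model}. It is a solution if $\dv X_u=0$.

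\medskip
\noindent{\em Step 2. \; The first solution}
\smallskip

\noindent If $p>4$, let $u_0=x$. If $p<4/3$, let $u_0=\int_0^y\lambda^{2-q}$. In both cases $u_0$ is Lipschitz and $\nabla u_0=g(y)e$ for a coordinate vector $e$. We have $X_{u_0}=(\lambda^{2-p},0)$ in the first case and $X_{u_0}=(0,1)$ in the second. So $u_1=u_0\circ F^{-1}$ is a solution. The weight of the linearized equation is
\[
w:=\lambda^{2-p}g^{p-2}=\begin{cases}\lambda^{-\kappa},&p>4,\\ \lambda^{\kappa},&p<4/3.\end{cases}
\]

\medskip
\noindent{\em Step 3. \; A flat solution of an ordinary differential equation}
\smallskip

\noindent Consider on $(0,1]$ the system
\[
f'=\psi/w,\qquad\psi'=wf.
\]
Take solutions with $f(1/j)>0$, $\psi(1/j)=0$ and $f(1)+\psi(1)=1$. A subsequence converges to a nontrivial solution with $f,\psi\ge0$. Both functions are nondecreasing. Moreover $f>0$, since otherwise $f$ and $\psi$ would vanish on an interval. By \eqref{lam},
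\[
f(2^{1-k})\ge\psi(2^{-k})\int_{I_k}\frac1w\ge f(2^{-k-1})\int_{I_{k+1}}w\int_{I_k}\frac1w\ge c2^kf(2^{-k-1}).
\]
Hence $f(y)=\cO(y^n)$ for every $n$. We also have
\[
\psi(y/2)\int_{y/2}^y\frac1w\le f(y),\qquad\psi(y)\le\psi(y/2)+f(y)\int_{y/2}^yw.
\]
Together with $f''=f-w'f'/w$ and \eqref{lam}, this gives
\begin{equation}\label{der}
|f'|+|f''|\le Cy^{-C}f.
\end{equation}

\medskip
\noindent{\em Step 4. \; A supersolution}
\smallskip

\noindent Let $\Psi=f(y)\cos x$ for $0<y\le1$ and $\Psi=0$ for $y\le0$. Put $\bar u=u_0+\Psi$ and $Z=\nabla\Psi/g$. By \eqref{lam} and \eqref{der}, $|Z|+|DZ|\le Cy^{-C}f$ for $y>0$, and this tends to zero faster than any power of $y$. For small $y>0$, Taylor's formula for $|\xi|^{p-2}\xi$ at $\xi=e$ gives
\[
X_{\bar u}=X_{u_0}+w\bigl(\nabla\Psi+(p-2)\langle e,\nabla\Psi\rangle e\bigr)+wg\,E(Z),
\]
where $|E(Z)|\le C|Z|^2$ and $|DE(Z)|\le C|Z|$. In particular $X_{\bar u}-X_{u_0}\to0$ uniformly as $y\to0$.

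Since $(wf')'=wf$, the divergence of the middle term is $(2-p)wf\cos x$ if $e=(1,0)$, and $(p-2)wf\cos x$ if $e=(0,1)$. In both cases it equals $-|p-2|wf\cos x$. Therefore
\[
\dv X_{\bar u}\le-\tfrac12|p-2|\,wf+Cy^{-C}f^2\le0,\qquad|x|<1,\quad0<y<y_0,
\]
if $y_0=2^{-k_0}$ is small enough. Let $R=(-1,1)\times(-1,y_0)$ and $\Omega=F(R)$. By Step 1, the Lipschitz function $u_3=\bar u\circ F^{-1}$ is a supersolution in $\Omega$, and $u_3\ge u_1$.

\medskip
\noindent{\em Step 5. \; The second solution}
\smallskip

\noindent Let $u_2$ minimize $\int_\Omega\langle\sigma\nabla u,\nabla u\rangle^{p/2}$ in $u_3+W_0^{1,p}(\Omega)$. It solves \eqref{model}. The weak comparison principle, see Chapter 3 in \cite{HKM}, gives $u_1\le u_2\le u_3$. Hence $u_1=u_2$ in the rectangle $(-1,1)\times(-1,0)$.

On the other hand, $F$ is the identity on the line $y=y_0$, so near $iy_0$ the domain $\Omega$ is a half-disk. There $u_3-u_1$ is continuous up to the boundary and positive. Thus $u_3-u_1\notin W_0^{1,p}(\Omega)$, and $u_2\not\equiv u_1$.
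\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} G. Alessandrini, A small collection of open problems, {\em Rend. Istit. Mat. Univ. Trieste} 52 (2020), 591--600.

\bibitem{AS} G. Alessandrini and M. Sigalotti, Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two, {\em Ann. Acad. Sci. Fenn. Math.} 26 (2001), 249--266.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, {\em Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{Bj} J. Bj\"orn, Poincar\'e inequalities for powers and products of admissible weights, {\em Ann. Acad. Sci. Fenn. Math.} 26 (2001), 175--188.

\bibitem{BI1} B. Bojarski and T. Iwaniec, Analytical foundations of the theory of quasiconformal mappings in $\R^n$, {\em Ann. Acad. Sci. Fenn. Ser. A I Math.} 8 (1983), 257--324.

\bibitem{BI2} B. Bojarski and T. Iwaniec, $p$-harmonic equation and quasiregular mappings, {\em Banach Center Publ.} 19 (1987), 25--38.

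\bibitem{BCG} A. Bou-Rabee, W. Cooperman and S. Ganguly, Unique continuation on planar graphs, arXiv preprint, 2023.

\bibitem{GM1} S. Granlund and N. Marola, On the problem of unique continuation for the $p$-Laplace equation, {\em Nonlinear Anal.} 101 (2014), 89--97.

\bibitem{GM2} S. Granlund and N. Marola, Some remarks on sign changing solutions of a quasilinear elliptic equation in two variables, arXiv:1206.1474.

\bibitem{GK} C.-Y. Guo and M. Kar, Quantitative uniqueness estimates for $p$-Laplace type equations in the plane, arXiv:1512.00673.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, {\em Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{J} J. J\"a\"askel\"ainen, On reduced Beltrami equations and linear families of quasiregular mappings, {\em J. Reine Angew. Math.} 682 (2013), 49--64.

\bibitem{La} E. M. Landis, {\em Second Order Equations of Elliptic and Parabolic Type}, American Mathematical Society, 1998.

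\bibitem{LP} R. Luisto and P. Pankka, Sto\"ilow's theorem revisited, {\em Expo. Math.} 38 (2020), 303--318.

\bibitem{Man} J. J. Manfredi, $p$-harmonic functions in the plane, {\em Proc. Amer. Math. Soc.} 103 (1988), 473--479.

\bibitem{Mar} O. Martio, Counterexamples for unique continuation, {\em Manuscripta Math.} 60 (1988), 21--47.

\bibitem{Me1} C. Mercuri, Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation in the plane, arXiv:2609.34204.

\bibitem{Me2} C. Mercuri, Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation II: the degenerate elliptic case and higher dimensions, arXiv:2611.06694.

\bibitem{ME} N. G. Meyers and A. Elcrat, Some results on regularity for solutions of non-linear elliptic systems and quasi-regular functions, {\em Duke Math. J.} 42 (1975), 121--136.

\bibitem{Mo} J. Moser, On Harnack's theorem for elliptic differential equations, {\em Comm. Pure Appl. Math.} 14 (1961), 577--591.

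\bibitem{RV} M. Romney and V. Vellis, Bi-Lipschitz embedding of the generalized Grushin plane into Euclidean spaces, {\em Math. Res. Lett.} 24 (2017), 1177--1203.

\bibitem{Se} J. Serrin, Local behavior of solutions of quasi-linear equations, {\em Acta Math.} 111 (1964), 247--302.

\bibitem{Tu} P. Tukia, A quasiconformal group not isomorphic to a M\"obius group, {\em Ann. Acad. Sci. Fenn. Ser. A I Math.} 6 (1981), 149--160.

\end{thebibliography}

\end{document}
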